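\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb, enumerate}

\newcounter{defc}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{thm}{section}
\theoremstyle{definition}
\newtheorem{defn}[defc]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{The Range of a Random Lipschitz Function\\ is Determined by Flows}
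\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine, up to a constant factor, the expected range of a uniformly
chosen real-valued Lipschitz function on every graph of bounded degree.
The answer is a Thomson principle: put independent signs on the edges, and
choose unit flows to the vertices so as to minimize the expected maximum of
the resulting sums. This gives a necessary and sufficient condition for
flatness. We also show that the random Lipschitz function is equivalent, in
the convex order and up to constants, to the Lipschitz function nearest to
a Gaussian free field. For this model, these results answer two questions
of Peled, Samotij and Yehudayoff.
\end{abstract}

\section{Introduction}

A \emph{Lipschitz function} on a graph is a real function on the vertices
whose values at the two ends of each edge differ by at most one. We choose
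such a function uniformly, with its value at one vertex set to zero, and
ask how the distance between its largest and smallest values depends on the
graph.

Peled, Samotij and Yehudayoff~\cite{PSY} proved that on a sufficiently
strong $n$-vertex expander, a random integer-valued Lipschitz function has
range $O(\log\log n)$. They asked what happens for real-valued functions.
They also raised two questions about arbitrary graphs: whether flatness can
be characterized by a condition on the graph, and whether random Lipschitz
functions can be related to the Gaussian free field (see also~\cite{BS}).
The relation cannot be the naive one, since on a bounded-degree expander
the free field has range of order $\sqrt{\log n}$.

Most later work treats particular families of graphs. For integer-valued
models there are results on weaker expanders~\cite{DP,KLP}, on lattices of
high dimension~\cite{Pel} and on trees~\cite{HS,PSYtrees}. The real-valued
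model, also called the hammock model, goes back to Brascamp, Lieb and
Lebowitz~\cite{BLL}. Mi\l o\'s and Peled~\cite{MP} proved lower bounds for
it in two dimensions, and Heller and Spinka~\cite{HS} proved that it
localizes on transient trees. The upper bounds for random surfaces
in~\cite{MagP,Sel} do not cover it. On general graphs, I\c{s}\i k and
Park~\cite{IP} showed that the range is at least $r/2$ with high
probability if all balls of radius $r$ have fewer than $c\log n$ vertices.

Here we answer both general questions for the real-valued model on graphs
of bounded degree. No expansion or symmetry is assumed. The result plays
the role for the range that the theorem of Ding, Lee and Peres~\cite{DLP}
plays for the cover time.

\subsection{Lipschitz functions and flows}

Throughout, $G=(V,E)$ is a connected simple graph with $n\ge2$ vertices and
a root $v_0$, and every vertex other than $v_0$ has degree at most $d$. The
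degree of $v_0$ is unrestricted, so zero boundary conditions are included:
glue the boundary to one vertex and discard loops and repeated edges. The
letters $c,C$ denote positive constants depending only on $d$, and
$a\asymp b$ means $cb\le a\le Cb$. We orient the edges, those at $v_0$
away from it, and write $\nabla_e\phi=\phi(x)-\phi(y)$ if $e$ goes from $y$
to $x$.

\begin{defn}[Random Lipschitz function]
Let $H$ be the space of functions $\phi\colon V\to\R$ with $\phi(v_0)=0$,
and let
\[
K=\{\phi\in H\colon |\nabla_e\phi|\le1\text{ for all }e\in E\}.
\]
We write $\mu$ for the uniform probability measure on $K$ and $f$ for a
sample from $\mu$.
\end{defn}

Put $\range(\phi)=\max\phi-\min\phi$. By symmetry,
$\E\range(f)=2\,\E\max f$.

\begin{defn}[Flow system]
A \emph{flow system} is a family $\theta=(\theta_v)_{v\in V}$ in which
$\theta_v\in\R^E$ is a unit flow from $v_0$ to $v$. That is,
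$\sum_e\theta_v(e)\nabla_e\phi=\phi(v)$ for all $\phi\in H$.
\end{defn}

\begin{thm}\label{thm:flows}
Let $(\eps_e)_{e\in E}$ be independent uniform signs. Then
\begin{equation}\label{eq:main}
\E\range(f)\ \asymp\ \min_{\theta}\ \E\max_{v\in V}\sum_{e\in E}\theta_v(e)\,\eps_e ,
\end{equation}
where the minimum is over all flow systems.
\end{thm}

Some remarks are in order.
\begin{enumerate}[(1)]
\item If the signs are replaced by standard Gaussians $(g_e)$, the minimum
is attained by the electrical currents and equals the expected maximum of
the free field. Up to constants, then, the two models differ only in the
noise placed on the edges.
\item The proof shows that both sides of \eqref{eq:main} are also
comparable to
\begin{equation}\label{eq:split}
\min_{\theta=\theta'+\theta''}\Big(\max_v\|\theta'_v\|_1+
\E\max_v\sum_e\theta''_v(e)g_e\Big).
\end{equation}
By the majorizing measure theorem~\cite{Tal}, the last term is determined
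up to constants by the distances $\|\theta''_u-\theta''_v\|_2$. This makes
the criterion for flatness purely geometric.
\item Let $f_M$ be a uniform integer-valued $M$-Lipschitz function. Then
$f_M/M$ converges to $f$ in law as $M\to\infty$~\cite{PSYtrees}, so
\eqref{eq:main} holds for $f_M/M$ once $M$ is large in terms of $G$. We
prove nothing for fixed $M$.
\end{enumerate}

\subsection{The Gaussian free field}

We make $H$ a Euclidean space by setting
$\ip\phi\psi=\sum_e\nabla_e\phi\,\nabla_e\psi$, with norm $\|\cdot\|$. The
\emph{Gaussian free field} $\Gamma$ is the standard Gaussian vector of $H$.
Let $\Pi\phi$ be the point of $K$ nearest to $\phi$.

\begin{defn}[Convex order and subgaussian vectors]
For random vectors $X,Y\in H$, write $X\preceq Y$ if
$\E\Phi(X)\le\E\Phi(Y)$ for all convex $\Phi\colon H\to\R$. Call $X$
\emph{$\sigma$-subgaussian} if
$\E e^{\ip bX}\le e^{\sigma^2\|b\|^2/2}$ for all $b\in H$.
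\end{defn}

\begin{thm}\label{thm:proj}
There is $t>0$, depending only on $d$, such that
\[
c\,\Pi(t\Gamma)\ \preceq\ f\ \preceq\ C\,\Pi(t\Gamma).
\]
\end{thm}

Thus every norm of $f$ has the same expectation, up to constants, as the
same norm of the projected free field. Both theorems rest on an extremal
property: $f$ is essentially the largest random Lipschitz function whose
linear statistics have tails no heavier than those of $\Gamma$.

\begin{thm}\label{thm:extremal}
\begin{enumerate}[(i)]
\item The function $f$ is $C$-subgaussian.
\item Every $1$-subgaussian random element $\psi$ of $K$ satisfies
$\psi\preceq Cf$.
\end{enumerate}
\end{thm}

When $G$ is a star centered at $v_0$, part (ii) says that a bounded
subgaussian vector is dominated by independent bounded variables. This
special case is a form of the Bernoulli theorem of Bednorz and
Lata\l a~\cite{BL}; compare Liu and Zadik~\cite{LZ}.

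\subsection{Consequences}

First, the order of the range depends only on the coarse geometry of the
graph.

\begin{cor}\label{cor:rough}
Let $G,G'$ be connected graphs, each with at least two vertices and maximum
degree at most $d$, and let $f,f'$ be their random Lipschitz functions.
Suppose that $\Theta\colon V(G')\to V(G)$ is at most $\ell$-to-one, sends
neighbors to vertices at distance at most $\ell$, and has an $\ell$-dense
image. Then
\[
\E\range(f)\le C(d,\ell)\,\E\range(f').
\]
\end{cor}

So, among graphs of bounded degree, adding edges increases the expected
range by at most a constant factor, and roughly isometric graphs have
comparable expected ranges. Next, we find all moments of the increments.

\begin{cor}\label{cor:moments}
For all $u,v\in V$ and $p\ge1$,
\[
\big(\E|f(u)-f(v)|^p\big)^{1/p}\asymp
\max\{\psi(u)-\psi(v)\colon\psi\in K,\ \|\psi\|^2\le p\}.
\]
\end{cor}

The unit ball of $H$ lies in $K$, so the case $p=2$ says that
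$\Var(f(u)-f(v))$ is comparable to the effective resistance between $u$ and
$v$. The case $p=\log n$ explains the iterated logarithm of~\cite{PSY}. On
a bounded-degree graph with a fixed spectral gap, a function with
$\|\psi\|^2\le\log n$ is within $1$ of its average at all but $O(\log n)$
vertices. Balls grow exponentially, so if $\psi$ is also Lipschitz then its
range is $O(\log\log n)$. Since
$\E\max f\le n^{1/p}\max_v(\E|f(v)|^p)^{1/p}$, the same bound holds for
$\E\range(f)$.

On transitive graphs the range can be estimated from volume growth alone.

\begin{cor}\label{cor:trans}
Let $G$ be vertex-transitive, let $B(r)$ be the size of a ball of radius
$r$, and let $r_*$ be the largest integer with $B(r_*)\le n^{1/3}$. Put
\[
S(\rho)=\sum_{r=1}^{\rho}r\min\Big\{1,\frac{\log n}{B(r)}\Big\}.
\]
Then $c\sqrt{S(r_*)}\le\E\range(f)\le C\sqrt{S(\diam G)}$.
\end{cor}

For example, on the $k$-dimensional torus with equal sides the expected
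range has order $\log n$ if $k=2$ and $(\log n)^{1/k}$ if $k\ge3$.

\subsection{Proof idea}

The difficulty comes from \emph{tight} edges, across which $f$ changes by
almost one. Large clusters of tight edges are rare under $\mu$ (compare
\cite{CP,MP}). We show that they stay rare under a wide class of
log-concave reweightings of $\mu$, provided that the barycenter of the
reweighted measure lies in $\frac12K$. We then arrange both halves of the
proof so that only such reweightings occur.

For Theorem~\ref{thm:extremal}(i), it suffices to bound the covariance of
the exponential tilts of $\mu$ with barycenter in $\frac12K$. We use the
classical $L^2$ method, which expresses a variance through a vector field
tangent to $\partial K$. With high probability, a bounded local change
makes a given edge exactly tight, and this forces the field to be nearly
constant across that edge. The exceptional event is absorbed by the
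recently proved Kannan--Lov\'asz--Simonovits inequality.

For part (ii), suppose that $\psi$ takes finitely many values $\psi_i$. We
look for a random index $I$, coupled with $f$, such that
$\E[f\mid I=i]$ is essentially $c\psi_i$. We draw $I$ by a softened linear
classifier applied to a noisy copy $f+t\Gamma$. If the conditional means
are as required, then they lie in $\frac12K$. Tight edges are then rare, so
a small shift of $\Gamma$ can be hidden by shifting $f$ the opposite way.
It follows that $I$ says little about $\Gamma$, and this bounds the
parameters of the classifier. Borsuk's theorem turns the a priori bound
into the existence of a solution.

Shifting a configuration while tight clusters move rigidly is an idea from
Mermin--Wagner arguments~\cite{MP,Ric}. Zadik~\cite{Zad} and Liu and
Zadik~\cite{LZ} bound suprema from below through noisy observations.
Log-concave cells were used to realize convex domination by a Gaussian in
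the work of Hua, Song and Tudose~\cite{HST}.

\subsection{Readers' guide}

Section~\ref{sec:prel} lists the results we quote and proves the estimates
on tight edges. Section~\ref{sec:upper} proves
Theorem~\ref{thm:extremal}(i). Section~\ref{sec:lower} proves
Theorem~\ref{thm:extremal}(ii) and Theorem~\ref{thm:proj}.
Theorem~\ref{thm:flows} and the corollaries are deduced in
Section~\ref{sec:range}. Open problems are in Section~\ref{sec:sum}.

\section{Preliminaries}\label{sec:prel}

We write $D$ for derivatives in the Euclidean space $H$, keeping $\nabla_e$
for differences along edges. Entropy (differential or discrete) is denoted
by $\Ent$, and relative entropy by $\KL$. The \emph{slack} of an edge is
$s_e=s_e(\phi)=1-|\nabla_e\phi|$.

\subsection{Quoted results}

The next three theorems hold with an absolute constant $L\ge1$, which we
fix.

\begin{thm}[van Handel {\cite[Theorem 1.1]{vH}}, extending \cite{Tal}]
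\label{thm:vH}
If $X\in H$ is $\sigma$-subgaussian, then $X\preceq L\sigma\Gamma$.
\end{thm}

\begin{thm}[Bednorz and Lata\l a \cite{BL}]\label{thm:BL}
Every finite family $(\theta_v)$ in $\R^E$ can be written as
$\theta_v=\theta_v'+\theta_v''$ so that
\[
\max_v\|\theta_v'\|_1+\E\max_v\theta_v''\cdot g\le L\,\E\max_v\theta_v\cdot\eps .
\]
\end{thm}

\begin{thm}[Bizeul, Klartag and Lehec {\cite[Theorem 1.1]{BKL}}]
\label{thm:KLS}
Every log-concave probability measure $\nu$ on a Euclidean space satisfies
$\Var_\nu W\le L\|\Cov\nu\|_{\mathrm{op}}\,\E_\nu\|DW\|^2$ for all
$W\in W^{1,2}(\nu)$.
\end{thm}

The last statement is the Kannan--Lov\'asz--Simonovits conjecture, which
was also settled by Song and Zhang. We use it only in
Section~\ref{sec:upper}. We also need the fact~\cite{BM,Fra} that a random
vector $Z\in\R^m$ with a log-concave density $\rho$ satisfies
\begin{equation}\label{eq:fradelizi}
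\log\sup\rho\ \le\ m-\Ent(Z)\ \le\ m+\log\rho(\E Z).
\end{equation}

\subsection{Tight edges}

Let $\xi\in H$ have independent values at the vertices $x\ne v_0$, each
uniform on $[-\frac18,\frac18]$. Note that $\xi\in\frac14K$.

\begin{defn}[Balanced measure]
A probability measure on $K$ is \emph{balanced} if its barycenter lies in
$\frac12K$ and its density is proportional to $\phi\mapsto\E h(\phi+\xi)$
for some log-concave $h\colon H\to(0,\infty)$.
\end{defn}

Balanced measures are log-concave by Pr\'ekopa's theorem, and $\mu$ is
balanced. Given $\eta\in(0,1]$ and $A\subseteq E$, let $T_A$ be the event
that $s_e\le\eta$ for all $e\in A$.

\begin{lemma}[tight edges are rare]\label{lem:peierls}
If $\nu$ is balanced, then for all $\eta\in(0,1]$, $e\in E$ and
$A\subseteq E$,
\[
\nu(s_e\le\eta)\le C\eta\qquad\text{and}\qquad
\nu(T_A)\le(C\eta)^{|A|/(2d)}.
\]
\end{lemma}

\begin{proof}
Let $\rho$ be the density of $\nabla_e\phi$ under $\nu$ and let
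$m\in[-\frac12,\frac12]$ be its mean. If $|z|\ge\frac34$, then by
\eqref{eq:fradelizi} and log-concavity, $\rho\ge\rho(z)/3$ between $m$ and
$z$. Hence $\rho(z)\le12$, which gives the first bound. In particular
$\E_\nu\log s_e\ge-C$.

For the second bound, take a spanning forest of the graph formed by $A$.
Choose a root in each tree, taking $v_0$ when it is present, and let $U$ be
the set of the other vertices of the forest. Then $|U|\ge|A|/(2d)$. Let
$Z\in\R^{U}$ list the gradients of $\phi$ along the forest. Given $\phi$
outside $U$, the map $\phi|_U\mapsto Z$ is affine and preserves volume.

Realize $\nu$ as the first marginal of a pair $(\phi,\zeta)$ with density
proportional to $h(\phi+\zeta)$ on the product of $K$ and the support of
$\xi$. The chain rule gives
\[
\Ent(Z)\ge\Ent\big(\phi|_U\bigm|\phi|_{V\setminus U}\big)
\ge\sum_{x\in U}\Ent\big(\phi(x)\bigm|\phi|_{V\setminus\{x\}},\,\phi+\zeta\big).
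\]
Under the last conditioning, $\phi(x)$ is uniform on the intersection of
two intervals. One has length $\frac14$ and contains $\phi(x)$. The other
contains all points within $\min_{e\ni x}s_e$ of $\phi(x)$. The
intersection thus has length at least $\frac18\prod_{e\ni x}s_e$, and so
$\Ent(Z)\ge-C|U|$. By \eqref{eq:fradelizi}, the density of $Z$ is at most
$C^{|U|}$. Therefore $\nu(T_A)\le\min\{1,(C\eta)^{|U|}\}$.
\end{proof}

\begin{lemma}\label{lem:xi}
If $f$ and $\xi$ are independent, then $f+\xi\preceq Cf$.
\end{lemma}

\begin{proof}
Let $U\subseteq V\setminus\{v_0\}$ be an independent set of $G$. Given $f$
outside $U$, the values on $U$ are independent and uniform on intervals.
So $f(x)=m_x+\ell_x\zeta_x$ for $x\in U$, where $m_x,\ell_x$ are determined
by $f|_{V\setminus U}$, and the $\zeta_x$ are uniform on $[-1,1]$ and
independent of each other and of $f|_{V\setminus U}$. Since
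$\ell_x\ge\min_{e\ni x}s_e$, Lemma~\ref{lem:peierls} gives
$\E\ell_x\ge c$. By symmetry,
$\E[f\mid\zeta]=\sum_{x\in U}(\E\ell_x)\zeta_x\one_x$. Jensen's inequality
and the contraction principle now give $\xi\one_U\preceq Cf$. Split
$V\setminus\{v_0\}$ into $d+1$ independent sets. Then $f+\xi$ is an average
of $d+2$ vectors, each of which is $\preceq Cf$.
\end{proof}

\subsection{Clusters}\label{sec:clusters}

Call two edges \emph{adjacent} if they share a vertex other than $v_0$. The
\emph{clusters} of a set of edges are its connected components for this
relation. From now on, sums over $A$ run over non-empty connected sets of
edges.

Let $V(A)$ be the set of endpoints of the edges of $A$, and let
$\bar A\supseteq A$ consist of the edges with an endpoint in
$V(A)\setminus\{v_0\}$. Fix $o_A\in V(A)$, taking $o_A=v_0$ when possible.
For $b\in H$ put
\[
b_A=(b-b(o_A))\one_{V(A)}\in H,\qquad
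\beta_A=\Big(\sum_{e\in A}(\nabla_eb)^2\Big)^{1/2}.
\]
The gradient of $b_A$ vanishes outside $\bar A$. Distinct clusters share no
vertex except $v_0$, so for every $\omega\subseteq E$,
\begin{equation}\label{eq:rigid}
\nabla_e\Big(b-\sum_{A\text{ a cluster of }\omega}b_A\Big)=0
\qquad\text{for all }e\in\omega.
\end{equation}

At most $(2d)^{2k}$ connected sets of size $k$ contain a given edge
\cite[Lemma~2.1]{PSY}. Also $|\bar A|\le2d|A|$ and
$\max|b_A|\le|A|^{1/2}\beta_A$. We may therefore fix $\kappa\ge4$,
depending only on $d$, such that for all $e$, $A$ and $b$,
\begin{equation}\label{eq:kappa}
\sum_{A\colon e\in\bar A}\kappa^{-|A|}\le1,\qquad
4|\bar A|\le\kappa^{|A|},\qquad \|b_A\|\le\kappa^{|A|}\beta_A .
\end{equation}
Summing over edges, and using Cauchy--Schwarz on each edge for the second
bound, we get for all real coefficients $\lambda_A$
\begin{equation}\label{eq:sum}
\sum_A\kappa^{-|A|}\beta_A^2\le\|b\|^2,\qquad
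\Big\|\sum_A\lambda_Ab_A\Big\|^2\le\sum_A\kappa^{3|A|}\lambda_A^2\beta_A^2 .
\end{equation}

\section{The upper bound}\label{sec:upper}

For $a\in H$, let $\mu_a$ be the probability measure on $K$ with density
proportional to $e^{\ip a\phi}$. If its barycenter lies in $\frac12K$, then
$\mu_a$ is balanced, with $h=e^{\ip a\cdot}$. We fix such a measure and
call it $\nu$.

\subsection{Making an edge tight}

\begin{lemma}\label{lem:local}
For every $p>0$ there is $C_p$, depending only on $p$ and $d$, with the
following property. For each edge $e$ there is an event $\Omega_e$ with
$\nu(\Omega_e)\ge1-p$ such that
\[
\E_\nu[W^2\one_{\Omega_e}]\le C_p\,\E_\nu\|DW\|^2
\]
for all $W\in W^{1,2}(K)$ with zero trace on $K\cap\{\nabla_e\phi=1\}$.
\end{lemma}

\begin{proof}
Let $e$ go from $y$ to $x$, so that $x\ne v_0$. Let $Q$ be the set of
vertices of $G-v_0$ within distance $R$, in that graph, of
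$\{x,y\}\setminus\{v_0\}$. Call $\phi\in K$ \emph{loose} if
\begin{enumerate}[(a)]
\item every path of $R$ edges in $G-v_0$ starting at $x$ or $y$ has total
slack at least $4$, and
\item every edge meeting $Q$ has slack at least $\eta$.
\end{enumerate}
On a path violating (a), at least $R/2$ edges have slack at most $8/R$. By
Lemma~\ref{lem:peierls}, for large $R$ condition (a) fails with probability
at most $2(2d)^R(C/R)^{R/(4d)}$, and (b) fails with probability at most
$C\eta|Q|$. We choose $R$ and then $\eta$, depending only on $p$ and $d$,
so that $\phi$ is loose with probability at least $1-p$.

Let $\phi$ be loose. We construct $\phi'\in H$ which equals $\phi$ outside
$Q$, is Lipschitz on $G-e$, and has $\nabla_e\phi'=2$. If $y=v_0$, put
$\phi'(x)=2$. Otherwise, let $\tau$ be the point of
$[\phi(x)-2,\phi(x)+2]$ nearest to $0$, and put $\phi'(x)=\tau+1$ and
$\phi'(y)=\tau-1$. In both cases $|\phi'-\phi|\le4$ on $\{x,y\}$.

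By McShane's extension theorem, it is enough to check
$|\phi'(u)-\phi'(u')|\le\ell$ whenever $u,u'$ have prescribed values and
are joined in $G-e$ by a path of length $\ell$ with no prescribed inner
vertex. This is clear if $u,u'\notin Q$. If $\{u,u'\}=\{x,y\}$, then
$\ell\ge2$. In the remaining cases we may assume that $u\in\{x,y\}\cap Q$
and $u'\notin Q\cup\{y\}$. If $u'=v_0$, then
\[
|\phi'(u)|\le|\tau|+1\le\max\{1,|\phi(x)|-1\}\le\max\{1,|\phi(u)|\}\le\ell .
\]
If $u'\ne v_0$, then the path avoids $v_0$ and $\ell>R$, so (a) gives
$|\phi(u)-\phi(u')|\le\ell-4$. Thus $\phi'$ exists.

Moving from $\phi$ at most two thirds of the way to $\phi'$, we reach a
function $\phi^*\in K$ with $\nabla_e\phi^*=1$ and with slack at least
$\eta/3$ on all other edges meeting $Q$. Partition $K$ into fibers
according to the values outside $Q$, and let $\Omega_e$ be the union of the
fibers containing such a function. Then $\nu(\Omega_e)\ge1-p$.

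Let $P\subseteq\R^Q$ be one of these fibers. It is convex, and its
dimension and diameter are bounded in terms of $R$ and $d$. It contains a
half-ball of radius $\eta/6$ centered at $\phi^*$, whose flat face lies in
$\{\nabla_e\phi=1\}$. For almost every fiber, $W$ restricts to a Sobolev
function with zero trace on this face. The Friedrichs inequality on the
half-ball and the Poincar\'e inequality on $P$ then give
\[
\int_PW^2\le C(R,\eta,d)\int_P\sum_{u\in Q}\ip{DW}{\one_u}^2
\le C'(R,\eta,d)\int_P\|DW\|^2 .
\]

It remains to see that the density of $\nu$ varies by a bounded factor on
$P$. Let $u\ne v_0$ and $\alpha=|\ip a{\one_u}|$. Given the other values,
$\phi(u)$ has an exponential density of rate $\alpha$ on an interval. So
with probability at least $\frac12$, some edge at $u$ has slack at most
$1/\alpha$. Lemma~\ref{lem:peierls} gives $\alpha\le C$, as needed.
Integrating over the fibers completes the proof.
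\end{proof}

\subsection{Bounding the covariance}

\begin{prop}\label{prop:cov}
We have $\|\Cov\nu\|_{\mathrm{op}}\le C$.
\end{prop}

\begin{proof}
Let $\sigma^2$ be the largest eigenvalue of $\Cov\nu$, let $z$ be a unit
eigenvector for it, and put $g(\phi)=\ip z\phi-\E_\nu\ip z\phi$. We claim
that there is a vector field $w\in W^{1,2}(K;H)$, with zero normal trace on
$\partial K$, such that
\begin{equation}\label{eq:neumann}
\E_\nu\ip wz=\sigma^2,\qquad \E_\nu\|Dw\|_{\mathrm{HS}}^2\le\sigma^2 .
\end{equation}

Take smooth convex bodies $K_j$ decreasing to $K$, with probability
measures $\nu_j$ of density proportional to $e^{\ip a\phi}$. Solve the
Neumann problem
\[
\Delta u_j+\ip a{Du_j}=-(g-\E_{\nu_j}g)\quad\text{in }K_j,\qquad \E_{\nu_j}u_j=0 .
\]
Reilly's formula (see~\cite{KM}) and the convexity of $K_j$ give
$\E_{\nu_j}\|D^2u_j\|_{\mathrm{HS}}^2\le\Var_{\nu_j}g$. The Poincar\'e
constants of the $\nu_j$ are bounded in $j$, so the $u_j$ are bounded in
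$W^{2,2}(K)$. A weak limit point $u$ satisfies
$\E_\nu\|D^2u\|_{\mathrm{HS}}^2\le\sigma^2$ and
$\E_\nu\ip{Du}{D\zeta}=\E_\nu[g\zeta]$ for all smooth
$\zeta\colon H\to\R$. By Green's formula, $w=Du$ has zero normal trace.
Taking $\zeta=g$ completes the proof of \eqref{eq:neumann}.

Put $W_e=\nabla_ew$ and $J_e=\E_\nu\|DW_e\|^2$. Then
$\sum_eJ_e=\E_\nu\|Dw\|_{\mathrm{HS}}^2$, and $W_e$ has zero trace on
$K\cap\{\nabla_e\phi=1\}$. Apply Lemma~\ref{lem:local} with $p=1/(8L)$.
By Cauchy--Schwarz and Theorem~\ref{thm:KLS},
\[
(\E_\nu W_e)^2\le2\E_\nu[W_e^2\one_{\Omega_e}]+2p\,\E_\nu W_e^2
\le2C_pJ_e+2p\big((\E_\nu W_e)^2+L\sigma^2J_e\big).
\]
Hence $(\E_\nu W_e)^2\le(4C_p+\sigma^2/2)J_e$. Summing over $e$ and using
\eqref{eq:neumann},
\[
\sigma^4\le\|\E_\nu w\|^2\le(4C_p+\sigma^2/2)\,\sigma^2 ,
\]
so $\sigma^2\le8C_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extremal}(i)]
Let $\Lambda(a)=\log\E e^{\ip af}$ and let $\Lambda^*$ be its Legendre
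transform. Each interior point $\psi$ of $K$ is the barycenter of a unique
$\mu_a$, and $D^2\Lambda^*(\psi)=(\Cov\mu_a)^{-1}$. Both $\Lambda^*$ and
its derivative vanish at $0$. Proposition~\ref{prop:cov} therefore gives
$\Lambda^*(\psi)\ge\Lambda^*(\psi/2)\ge c\|\psi\|^2$ for all $\psi\in K$.
Thus
$\Lambda(a)=\sup_{\psi\in K}(\ip a\psi-\Lambda^*(\psi))\le C\|a\|^2$.
\end{proof}

\section{The lower bound}\label{sec:lower}

We first reduce convex domination to an a priori estimate. We then build a
transformation that shifts Lipschitz functions, and use it to prove that
estimate.

\subsection{Constructing the coupling}

\begin{defn}[Label]
A \emph{label} of a random vector $Y\in H$ is a random index
$I\in\{1,\dots,m\}$ which, given $Y$ and all other variables under
consideration, equals $i$ with probability
\[
q_i(Y)=\frac{e^{\ip{a_i}Y+\gamma_i}}{\sum_je^{\ip{a_j}Y+\gamma_j}}
\]
for some fixed $a_1,\dots,a_m\in H$ and $\gamma_1,\dots,\gamma_m\in\R$.
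\end{defn}

Each $q_i$ is log-concave, and is smooth with bounded derivative.

\begin{lemma}\label{lem:degree}
Let $0<t\le1$. Let $X,Z\in H$ be integrable random vectors such that
$(X,Z)$ and $(-X,-Z)$ have the same law, and such that $Y=X+Z$ satisfies
$t\Gamma\preceq Y$. Assume that for every label $I$ of $Y$,
\begin{equation}\label{eq:apriori}
\E[X\mid I]\in\tfrac14K\text{ almost surely}\quad\Longrightarrow\quad
\E[Z\mid I]\text{ is $\tfrac t{4L}$-subgaussian.}
\end{equation}
Then $\frac t{4L}\psi\preceq X$ for every $1$-subgaussian random element
$\psi$ of $K$.
\end{lemma}

\begin{proof}
Conditional expectations of $\psi$ are $1$-subgaussian and lie in $K$. By
approximation we may thus assume that $\psi$ takes values
$\psi_1,\dots,\psi_m$ with positive probabilities $\pi_1,\dots,\pi_m$.
Since $\E\psi=0$, the case $m=1$ is trivial, and in general $(\psi_i)_i$
lies in the linear space
\[
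\mathcal H=\Big\{a\in H^m\colon\sum_i\pi_ia_i=0\Big\}.
\]

For $a\in\mathcal H$, minimize $\E\log\sum_je^{\ip{a_j}Y+\gamma_j}$ over
all $\gamma$ with $\sum_j\pi_j\gamma_j=0$. On this hyperplane the function
is strictly convex and at least $\max_j\gamma_j$. So the minimizer is
unique and continuous in $a$, and by symmetry it is even in $a$. The first
order condition says that the label $I$ with parameters $(a,\gamma)$ has
law $\pi$. Define
\[
F\colon\mathcal H\to\mathcal H,\qquad F(a)=\big(\E[X\mid I=i]\big)_{i\le m}.
\]
This map is continuous and odd.

We claim that the set of $a$ for which $F(a)=(s\psi_i)_i$ for some
$s\in[0,\frac t{4L}]$ is bounded. Fix such an $a$. Put
$\Phi(y)=\max_j(\ip{a_j}y+\gamma_j)$ and $W=\E\Phi(t\Gamma)$. By
Theorem~\ref{thm:vH}, every $\frac tL$-subgaussian vector $U$ defined
together with $I$ satisfies
\begin{equation}\label{eq:width}
\E\ip{a_I}U=\E[\ip{a_I}U+\gamma_I]\le\E\Phi(U)\le W .
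\end{equation}
This applies to $U=4\E[X\mid I]=4s\psi_I$. By \eqref{eq:apriori} it also
applies to $U=4\E[Z\mid I]$. Hence $\E\ip{a_I}Y\le W/2$.

On the other hand, $\sum_iq_i(y)(\ip{a_i}y+\gamma_i)$ equals
$\log\sum_ie^{\ip{a_i}y+\gamma_i}$ minus the entropy of $(q_i(y))_i$, so it
is at least $\Phi(y)-\log m$. Therefore
\[
\E\ip{a_I}Y\ge\E\Phi(Y)-\log m\ge W-\log m ,
\]
and $W\le2\log m$. If $a\ne0$, the vector
$U=\frac tLa_I/\max_i\|a_i\|$ is centered and has norm at most $\frac tL$,
so it is $\frac tL$-subgaussian. Now \eqref{eq:width} gives
\[
\frac tL\,\min_i\pi_i\,\max_i\|a_i\|\le2\log m ,
\]
which proves the claim.

Let $\mathcal B$ be an open ball about $0$ in $\mathcal H$ containing all
these $a$. The segment from $0$ to $(\frac t{4L}\psi_i)_i$ avoids
$F(\partial\mathcal B)$, so the Brouwer degree of $F$ on $\mathcal B$ is
the same at its two ends. By Borsuk's theorem~\cite[\S4]{Dei}, the degree
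at $0$ is odd. Hence some label $I$ with law $\pi$ has
$\E[X\mid I]=\frac t{4L}\psi_I$, and Jensen's inequality finishes the
proof.
\end{proof}

We verify \eqref{eq:apriori} by reweighting. Let $\pi$ be the law of $I$,
let $\pi'$ be any probability vector, and put
\[
\P'=\sum_i\pi_i'\,\P(\,\cdot\mid I=i),\qquad k=\KL(\pi'\|\pi).
\]
On the variables other than $I$, the measure $\P'$ has density
$\sum_i\pi_i'q_i(Y)/\pi_i$ and relative entropy at most $k$ with respect to
$\P$. By the Gibbs variational principle, $\E[Z\mid I]$ is
$\sigma$-subgaussian provided that
\begin{equation}\label{eq:gibbs}
\ip b{\E'Z}\le\sigma\|b\|\sqrt{2k}\qquad\text{for all $\pi'$ and all $b\in H$}.
\end{equation}

\subsection{The shift and its properties}

Fix $\eta\in(0,1]$. Let $\chi\colon\R\to[0,1]$ be smooth, with
$\chi(z)=0$ for $|z|\le1-\eta$, $\chi(z)=1$ for $|z|\ge1-\eta/2$, and
$|\chi'|\le4/\eta$. Given $\phi$, select each edge $e$ independently with
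probability $\chi(\nabla_e\phi)$. The probability that $A$ is a cluster of
the selected set is
\[
p_A(\phi)=\prod_{e\in A}\chi(\nabla_e\phi)
\prod_{e\in\bar A\setminus A}\big(1-\chi(\nabla_e\phi)\big).
\]
It vanishes outside $T_A$, and by \eqref{eq:kappa}, for all $z\in H$,
\begin{equation}\label{eq:Dp}
\ip{Dp_A}z^2\le\eta^{-2}\kappa^{2|A|}\one_{T_A}\sum_{e\in\bar A}(\nabla_ez)^2 .
\end{equation}
For $b\in H$ define the smooth vector field
\[
w_b(\phi)=b-\sum_Ap_A(\phi)\,b_A ,
\]
which is linear in $b$. Averaging \eqref{eq:rigid} over the selected set
shows that
\begin{equation}\label{eq:tangent}
\nabla_ew_b(\phi)=0\qquad\text{whenever }s_e(\phi)\le\eta/2 .
\end{equation}
In particular, $w_b$ is tangent to $\partial K$.

\begin{lemma}\label{lem:shift}
Let $\nu$ be a probability measure on $K$ with bounded density. Suppose
that $\nu(T_A)\le\delta^{|A|}$ for all $A$, where $\delta\le\kappa^{-20}$.
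Then for every $b\in H$:
\begin{enumerate}
\item $\E_\nu\|b-w_b\|^2\le\kappa^4\delta\|b\|^2$;
\item $|\E_\nu\dv w_b|\le C\eta^{-1}\|b\|\sqrt{\KL(\nu\|\mu)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from \eqref{eq:sum} and $p_A\le\one_{T_A}$.
Since $w_b$ is linear in $b$, the second follows by rescaling $b$ once we
show that
\begin{equation}\label{eq:div}
\E_\nu\dv w_b\le\KL(\nu\|\mu)+C\eta^{-2}\|b\|^2 .
\end{equation}

Put $x_A=\kappa^{4|A|}\beta_A/\eta$. Call $A$ \emph{light} if $x_A\le1$ and
\emph{heavy} otherwise. By \eqref{eq:sum},
\begin{equation}\label{eq:Sigma}
\Sigma:=\sum_A\kappa^{|A|}\delta^{|A|/2}x_A^2\le\eta^{-2}\|b\|^2 .
\end{equation}
Define a transformation $T\colon K\to H$ by
\[
T(\phi)=\phi+b-\sum_{A\text{ light}}p_A(\phi)\,b_A .
\]
Let $\phi$ have law $\nu$. We bound the entropy of $T(\phi)$ from both
sides.

\medskip\noindent\textbf{From below.}
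Let $M=DT-\mathrm{Id}$. By \eqref{eq:sum}, \eqref{eq:Dp} and
\eqref{eq:kappa},
\[
\|Mz\|^2\le\sum_{A\text{ light}}\kappa^{3|A|}\beta_A^2\ip{Dp_A}z^2
\le\sum_A\kappa^{-3|A|}\sum_{e\in\bar A}(\nabla_ez)^2\le\tfrac14\|z\|^2 .
\]
So $T$ is injective on the convex set $K$, and
$\log\det DT\ge\tr M-\|M\|_{\mathrm{HS}}^2$. By \eqref{eq:Dp},
$\|Dp_A\|\le\eta^{-1}\kappa^{|A|}\one_{T_A}$. Summing the first inequality
above over an orthonormal basis thus gives
$\E_\nu\|M\|_{\mathrm{HS}}^2\le\Sigma$. Moreover,
\[
\E_\nu|\tr M-\dv w_b|\le\sum_{A\text{ heavy}}\|b_A\|\,\E_\nu\|Dp_A\|
\le\sum_{A\text{ heavy}}\delta^{|A|}x_A\le\Sigma .
\]
Since $\Ent(\phi)=\log\vol K-\KL(\nu\|\mu)$, we obtain
\begin{equation}\label{eq:entlow}
\Ent(T(\phi))\ge\log\vol K-\KL(\nu\|\mu)+\E_\nu\dv w_b-2\Sigma .
\end{equation}

\medskip\noindent\textbf{From above.}
The function $T(\phi)$ need not be Lipschitz. Record its excess on $e$ by
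the integer $N_e=\lceil(|\nabla_eT(\phi)|-1)_+\rceil$, and put
$y_e=4|\nabla_eb|/\eta$. If $s_e(\phi)\le\eta/2$, then by
\eqref{eq:tangent},
\[
\nabla_e(T(\phi)-\phi)=\sum_{A\text{ heavy}}p_A(\phi)\nabla_eb_A ,
\]
and $|\nabla_eb_A|\le x_A$. If $s_e(\phi)>\eta/2$, note that by
\eqref{eq:kappa} the light sets contribute at most $\eta/4$ to
$|\nabla_e(T(\phi)-\phi)|$. The excess is then at most
$(|\nabla_eb|-\eta/4)_+$. In both cases,
\[
N_e\le2y_e\one_{\{y_e>1\}}+2\sum_{A\text{ heavy},\ e\in\bar A}x_A\one_{T_A}.
\]
Take expectations, and use the subadditivity of the square root and the
fact that $x_A>1$ for heavy $A$. This gives
\begin{equation}\label{eq:excess}
\sum_e\Big(\E_\nu N_e+\sqrt{\E_\nu N_e}\Big)
\le4\sum_ey_e^2+4\Sigma\le C\eta^{-2}\|b\|^2 .
\end{equation}

For $u\in\R^E$ let
$K_u=\{\phi\in H\colon|\nabla_e\phi|\le1+u_e\text{ for all }e\}$. By the
Brunn--Minkowski inequality, $\log\vol K_u$ is concave in $u$. So for
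$u\ge0$, Lemma~\ref{lem:peierls} applied to $\mu$ gives
\[
\log\frac{\vol K_u}{\vol K}\le
\liminf_{s\downarrow0}\frac1s\log\frac1{\mu(K_{-su})}\le C\sum_eu_e .
\]
A non-negative integer random variable with mean $\lambda$ has entropy at
most $\log(1+\lambda)+\lambda\log(1+1/\lambda)\le2\sqrt\lambda$. Since
$T(\phi)\in K_N$, it follows from \eqref{eq:excess} that
\[
\Ent(T(\phi))\le\sum_e\Ent(N_e)+\E_\nu\log\vol K_N
\le\log\vol K+C\eta^{-2}\|b\|^2 .
\]
Together with \eqref{eq:entlow} and \eqref{eq:Sigma}, this proves
\eqref{eq:div}.
\end{proof}

\subsection{Deriving the domination}

\begin{proof}[Proof of Theorem~\ref{thm:extremal}(ii)]
Let $f,\xi,\Gamma$ be independent, and put $X=f+\xi$, $Z=t\Gamma$ and
$Y=X+Z$. Then $t\Gamma\preceq Y$ by Jensen's inequality. By
Lemmas~\ref{lem:degree} and~\ref{lem:xi}, it suffices to prove
\eqref{eq:apriori} for some $t$ depending only on $d$.

Let $I$ be a label of $Y$ with $\E[X\mid I]\in\frac14K$. Given $I=i$, the
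density of $f$ is proportional to $\E h(\phi+\xi)$, where
$h(y)=\E q_i(y+t\Gamma)$ is log-concave. Its barycenter lies in $\frac12K$
because $\xi\in\frac14K$. So each of these conditional laws is balanced.
The law $\nu$ of $f$ under $\P'$ is a mixture of them, and
Lemma~\ref{lem:peierls} gives $\nu(T_A)\le\delta^{|A|}$ with
$\delta=(C\eta)^{1/(2d)}$. Fix $\eta$ so that $\delta\le\kappa^{-20}$ and
$\kappa^2\sqrt\delta\le1/(8L)$.

Let $\rho(Y)$ be the density of $\P'$. Integrate by parts, first in
$\Gamma$ and then in $f$. No boundary term appears, by \eqref{eq:tangent},
so
\[
\E'\ip\Gamma{w_b(f)}=t\,\E\ip{D\rho(Y)}{w_b(f)}=-t\,\E_\nu\dv w_b .
\]
Since $\KL(\nu\|\mu)\le k$, Lemma~\ref{lem:shift} bounds this by
$Ct\eta^{-1}\|b\|\sqrt{2k}$.

Next put $r=b-w_b(f)$. As $\Gamma$ is independent of $f$ under $\P$, we
have $\E\exp(\lambda\ip\Gamma r-\lambda^2\|r\|^2/2)=1$ for all
$\lambda>0$. Hence
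$\lambda\E'\ip\Gamma r\le k+\lambda^2\E'\|r\|^2/2$. Optimizing over
$\lambda$ and using Lemma~\ref{lem:shift} again,
\[
\E'\ip\Gamma r\le\sqrt{2k\,\E'\|r\|^2}\le\frac1{8L}\|b\|\sqrt{2k}.
\]
Choose $t\le1$ with $Ct/\eta\le1/(8L)$. Adding the two bounds and
multiplying by $t$ gives \eqref{eq:gibbs} with $\sigma=t/(4L)$.
\end{proof}

The same scheme applies to the projected free field.

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
Put $Y=t\Gamma$, $X=\Pi Y$ and $Z=Y-X$, where $t\le1$. Both $\Pi$ and
$\mathrm{Id}-\Pi$ are odd and $1$-Lipschitz. By Gaussian concentration $X$
is $1$-subgaussian, so $X\preceq Cf$ by Theorem~\ref{thm:extremal}(ii). For
the converse it suffices, by Theorem~\ref{thm:extremal}(i) and
Lemma~\ref{lem:degree}, to prove \eqref{eq:apriori} for small $t$.

Let $I$ be a label of $Y$ with $\E[X\mid I]\in\frac14K$. Given $I=i$, the
law of $\Gamma$ has a log-concave density with respect to the Gaussian
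measure, so it satisfies the Gaussian concentration
inequality~\cite{Led}. For any choice of signs, $\sum_{e\in A}\pm\nabla_eX$
is a $t|A|^{1/2}$-Lipschitz function of $\Gamma$ with conditional mean at
most $|A|/4$. Hence, for every $A\subseteq E$,
\[
\P\big(|\nabla_eX|=1\text{ for all }e\in A\bigm|I=i\big)\le\delta^{|A|},
\qquad\delta=2e^{-1/(4t^2)} .
\]
The same bound therefore holds under $\P$ and under $\P'$.

By Talagrand's transport inequality~\cite{Led}, we can couple $Y$ with a
vector $Y'$, distributed as $Y$ is under $\P'$, so that
$\E\|Y-Y'\|^2\le2t^2k$. Put $Z'=Y'-\Pi Y'$. Let $\omega$ be the set of
edges on which $\Pi Y$ or $\Pi Y'$ has zero slack. If $A\subseteq\omega$,
then one of the two functions has zero slack on at least half of $A$. So
$\P(A\subseteq\omega)\le(4\sqrt\delta)^{|A|}$.

Let $r$ be the sum of $b_A$ over the clusters $A$ of $\omega$. For small
$t$, \eqref{eq:sum} gives
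$\E\|r\|^2\le4\kappa^4\sqrt\delta\,\|b\|^2\le\|b\|^2/(4L)^2$. The vectors
$Z$ and $Z'$ are normal to $K$ at $\Pi Y$ and $\Pi Y'$, so by
\eqref{eq:rigid} both are orthogonal to $b-r$. As $\E Z=0$,
\[
\ip b{\E Z'}=\E\ip r{Z'-Z}\le\frac{\|b\|}{4L}\,t\sqrt{2k}.
\]
This is \eqref{eq:gibbs} with $\sigma=t/(4L)$.
\end{proof}

\section{The range}\label{sec:range}

\subsection{The flow formula}

\begin{proof}[Proof of Theorem~\ref{thm:flows}]
Let $\theta=\theta'+\theta''$ be a flow system. Then
\[
f(v)=\theta_v\cdot\nabla f\le\|\theta_v'\|_1+\theta_v''\cdot\nabla f .
\]
Theorems~\ref{thm:extremal}(i) and~\ref{thm:vH} give $f\preceq C\Gamma$.
Also, $\nabla\Gamma$ has the law of an orthogonal projection of $g$.
Therefore
$\E\max_v\theta_v''\cdot\nabla f\le C\,\E\max_v\theta_v''\cdot g$. So
$\E\max f$ is at most $C$ times \eqref{eq:split}. By
Theorem~\ref{thm:BL}, the quantity \eqref{eq:split} is at most $L$ times
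the minimum in \eqref{eq:main}.

For the converse, note that $\theta\mapsto\E\max_v\theta_v\cdot\eps$ is
convex, piecewise linear and non-negative. It thus attains its minimum on
the affine space of flow systems, say at $\theta$. Its subgradients at
$\theta$ are the families $(\E[\eps\one_{\{U=v\}}])_{v\in V}$, where $U$ is
a vertex maximizing $\theta_v\cdot\eps$ and ties are broken by any random
rule.

Each $\theta_v$ may be changed by an arbitrary circulation. So by
minimality, some such $U$ makes every $\E[\eps\one_{\{U=v\}}]$ orthogonal
to all circulations, and hence a gradient. Thus
$\E[\eps\mid U]=\nabla\psi$ for a random $\psi\in H$. Clearly $\psi\in K$,
and $\psi$ is $1$-subgaussian by Jensen's inequality. By
Theorem~\ref{thm:extremal}(ii),
\[
\E\max_v\theta_v\cdot\eps=\E\,\theta_U\cdot\nabla\psi=\E\psi(U)
\le\E\max\psi\le C\,\E\max f.\qedhere
\]
\end{proof}

\subsection{Proofs of the corollaries}

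\begin{proof}[Proof of Corollary~\ref{cor:rough}]
In this proof constants may also depend on $\ell$. Let $v_0'$, $H'$ and
$K'$ be the root, the space and the polytope of $G'$. The linear map
$T\phi=\phi\circ\Theta-\phi(\Theta v_0')$ sends $K$ into $\ell K'$. Replace
each edge of $G'$ by a shortest path between the images of its ends. Each
edge of $G$ is used at most $C$ times, so $T\colon H\to H'$ has norm at
most $C$. By Theorem~\ref{thm:extremal}(i) for $G$, the vector $Tf$ is
$C$-subgaussian, and by part (ii) for $G'$ we get $Tf\preceq Cf'$. Finally,
$\range(f)\le\range(Tf)+2\ell$, and $\E\range(f')\ge c$ by
Lemma~\ref{lem:xi}.
\end{proof}

The remaining lower bounds use the following test functions.

\begin{lemma}\label{lem:bumps}
Let $p>0$ and let $\psi_1,\dots,\psi_m\in H$ be orthogonal, with
$\|\psi_i\|^2\le p$ and $m\le e^p$. Let $\psi$ take each of the values
$\pm\psi_i$ with probability $e^{-p}/2$, and be $0$ otherwise. Then $\psi$
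is $1$-subgaussian.
\end{lemma}

\begin{proof}
We have $\sum_i\ip b{\psi_i}^2\le p\|b\|^2$, $e^{-p}p^j\le j!$ and
$(2j)!\ge2^j(j!)^2$. Hence
\[
\E e^{\ip b\psi}=1+e^{-p}\sum_{j\ge1}\sum_i\frac{\ip b{\psi_i}^{2j}}{(2j)!}
\le\sum_{j\ge0}\frac{\|b\|^{2j}}{2^jj!}=e^{\|b\|^2/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:moments}]
For the lower bound, apply Lemma~\ref{lem:bumps} with $m=1$ to a maximizer,
and then Theorem~\ref{thm:extremal}(ii) to the convex function
$|\phi(u)-\phi(v)|^p$.

For the upper bound, write $\phi(u)-\phi(v)=\ip a\phi$. The support
function of an intersection of convex bodies is the infimal convolution of
their support functions. So the maximum in the statement equals
$\max_K\ip{a'}\cdot+\sqrt p\,\|a''\|$ for some decomposition $a=a'+a''$.
The first term bounds $|\ip{a'}f|$. By Theorem~\ref{thm:extremal}(i), the
$L^p$ norm of $\ip{a''}f$ is at most $C$ times the second.
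\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trans}]
Put $m_r=\min\{1,\log n/B(r)\}$, a non-increasing sequence.

For the lower bound we may assume that $S=S(r_*)>0$. For $x\in V$ let
\[
\phi_x(u)=S^{-1/2}\sum_{r=1}^{r_*}m_r\,\big(r-\dist(x,u)\big)_+ .
\]
This function has range $\sqrt S$. It is $\sqrt2$-Lipschitz, since
$(\sum_rm_r)^2\le2\sum_{r\le r'}m_{r'}=2S$. Furthermore,
\[
\sum_e(\nabla_e\phi_x)^2\le\frac{2d}S\sum_{r\le r'\le r_*}m_rB(r)\,m_{r'}\le2d\log n .
\]
As $B(2r_*)\le B(r_*)^2$, there are $m\ge n^{1/3}$ vertices at mutual
distances greater than $2r_*$. For these vertices $x$, the functions
$(\phi_x-\phi_x(v_0))/\sqrt{6d}$ are orthogonal elements of $K$ with
squared norm at most $\log m$. Lemma~\ref{lem:bumps} with $p=\log m$ and
Theorem~\ref{thm:extremal}(ii) give $\E\range(f)\ge c\sqrt S$.

For the upper bound let $S=S(\diam G)\ge c$, and let $k_1\ge0$ be the least
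integer with $2^{k_1}\ge\diam G$. Start a walk at $v$. At step
$k=0,\dots,k_1$, move along a uniformly chosen geodesic to a uniform vertex
of the ball of radius $2^k$ about the current position. Let
$\theta_{v,k}$ be the expected flow of step $k$. The final position is
uniform, so $\sum_k\theta_{v,k}\cdot\nabla f=\bar f-f(v)$, where $\bar f$
is the average of $f$.

Clearly $\|\theta_{v,k}\|_1\le2^k$. If step $k$ were started once from
every vertex, then by transitivity each vertex would be visited at most
$2^k+1$ times on average. For $k\ge1$, the step starts at any given vertex
with probability at most $1/B(2^{k-1})$. Hence
$\|\theta_{v,k}\|_\infty\le2^{k+1}/B(2^{k-1})$.

Let $\theta_v''$ be the sum of $\theta_{v,k}$ over those $k\ge1$ with
$B(2^{k-1})>\log n$, and let $\theta_v'$ be the sum of the others. Every
index $k$ occurring in $\theta_v'$ has $4^k\le CS$, so
$\|\theta_v'\|_1\le C\sqrt S$. With sums over the indices occurring in
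$\theta_v''$,
\[
\|\theta_v''\|_2^2\le2\sum_{j\le k}\|\theta_{v,j}\|_1\|\theta_{v,k}\|_\infty
\le\frac8{\log n}\sum_k4^km_{2^{k-1}}\le\frac{CS}{\log n}.
\]
By Theorem~\ref{thm:extremal}(i) and a union bound over $v$, we get
$\E\max_v|\bar f-f(v)|\le C\sqrt S$.
\end{proof}

\section{Summary and future work}\label{sec:sum}

On graphs of bounded degree, the random real-valued Lipschitz function is
described up to constants by two constraints: it is Lipschitz, and it is
dominated by the free field. It is as large as these constraints allow, and
its expected range is the value of a convex problem over flows.

Our results do not cover integer-valued functions with a fixed Lipschitz
constant, or homomorphisms to $\Z$. The proofs use log-concavity and
arbitrarily small shifts, and neither is available there. The examples of
Heller and Spinka~\cite{HS} show that resistance does not govern those
models on general locally finite graphs. Does \eqref{eq:main} hold for them
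on vertex-transitive graphs of at least cubic growth?

The bound on the degrees cannot simply be dropped. On the complete graph
the range of $f$ is close to $1$, while the right side of \eqref{eq:main}
tends to $0$. It would be interesting to find a formula valid for all
graphs. One may also look for a version of \eqref{eq:main} for other even
convex potentials $U$, with the signs replaced by independent variables of
density proportional to $e^{-U}$.

\begin{thebibliography}{99}

\bibitem{BL}
W.~Bednorz and R.~Lata\l a, \emph{On the boundedness of Bernoulli
processes}, Ann. of Math. \textbf{180} (2014).

\bibitem{BS}
I.~Benjamini and G.~Schechtman, \emph{Upper bounds on the height difference
of the Gaussian random field and the range of random graph homomorphisms
into $\Z$}, Random Structures Algorithms \textbf{17} (2000).

\bibitem{BKL}
P.~Bizeul, B.~Klartag, and J.~Lehec, \emph{Presenting a proof of the
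Kannan--Lov\'asz--Simonovits conjecture}, arXiv:2610.05474.

\bibitem{BM}
S.~Bobkov and M.~Madiman, \emph{The entropy per coordinate of a random
vector is highly constrained under convexity conditions}, IEEE Trans.
Inform. Theory \textbf{57} (2011).

\bibitem{BLL}
H.~J. Brascamp, E.~H. Lieb, and J.~L. Lebowitz, \emph{The statistical
mechanics of anharmonic lattices}, Bull. Inst. Internat. Statist.
\textbf{46} (1975).

\bibitem{CP}
O.~Cohen-Alloro and R.~Peled, \emph{Rarity of extremal edges in random
surfaces and other theoretical applications of cluster algorithms}, Ann.
Appl. Probab. \textbf{30} (2020).

\bibitem{Dei}
K.~Deimling, \emph{Nonlinear functional analysis}, Springer, 1985.

\bibitem{DLP}
J.~Ding, J.~R. Lee, and Y.~Peres, \emph{Cover times, blanket times, and
majorizing measures}, Ann. of Math. \textbf{175} (2012).

\bibitem{DP}
D.~Dong and J.~Park, \emph{Range of random $\Z$-homomorphisms on weak
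expanders}, arXiv:2604.03119.

\bibitem{Fra}
M.~Fradelizi, \emph{Sections of convex bodies through their centroid},
Arch. Math. \textbf{69} (1997).

\bibitem{HS}
A.~Heller and Y.~Spinka, \emph{Random homomorphisms and Lipschitz functions
on trees}, arXiv:2606.29426.

\bibitem{HST}
D.~M. Hua, A.~Song, and S.~Tudose, \emph{On Talagrand's convexity
conjecture}, preprint, 2026.

\bibitem{IP}
S.~I\c{s}\i k and J.~Park, \emph{Random Lipschitz functions on graphs with
weak expansion}, arXiv:2411.09640.

\bibitem{KM}
A.~V. Kolesnikov and E.~Milman, \emph{Brascamp--Lieb-type inequalities on
weighted Riemannian manifolds with boundary}, J. Geom. Anal. \textbf{27}
(2017).

\bibitem{KLP}
R.~A. Krueger, L.~Li, and J.~Park, \emph{Lipschitz functions on weak
expanders}, arXiv:2408.14702.

\bibitem{Led}
M.~Ledoux, \emph{The concentration of measure phenomenon}, American
Mathematical Society, 2001.

\bibitem{LZ}
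J.~Liu and I.~Zadik, \emph{A Bayesian proof of the Bernoulli theorem},
arXiv:2608.11031.

\bibitem{MagP}
A.~Magazinov and R.~Peled, \emph{Concentration inequalities for log-concave
distributions with applications to random surface fluctuations},
arXiv:2006.05393.

\bibitem{MP}
P.~Mi\l o\'s and R.~Peled, \emph{Delocalization of two-dimensional random
surfaces with hard-core constraints}, Comm. Math. Phys. \textbf{340}
(2015).

\bibitem{Pel}
R.~Peled, \emph{High-dimensional Lipschitz functions are typically flat},
Ann. Probab. \textbf{45} (2017).

\bibitem{PSY}
R.~Peled, W.~Samotij, and A.~Yehudayoff, \emph{Lipschitz functions on
expanders are typically flat}, Combin. Probab. Comput. \textbf{22} (2013);
arXiv:1203.3930.

\bibitem{PSYtrees}
R.~Peled, W.~Samotij, and A.~Yehudayoff, \emph{Grounded Lipschitz functions
on trees are typically flat}, Electron. Commun. Probab. \textbf{18} (2013).

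\bibitem{Ric}
T.~Richthammer, \emph{Translation-invariance of two-dimensional Gibbsian
point processes}, Comm. Math. Phys. \textbf{274} (2007).

\bibitem{Sel}
M.~Sellke, \emph{Localization of random surfaces with monotone potentials
and an FKG-Gaussian correlation inequality}, arXiv:2402.18737.

\bibitem{Tal}
M.~Talagrand, \emph{Regularity of Gaussian processes}, Acta Math.
\textbf{159} (1987).

\bibitem{vH}
R.~van Handel, \emph{On the subgaussian comparison theorem},
arXiv:2512.18588.

\bibitem{Zad}
I.~Zadik, \emph{A Bayesian proof and interpretation of Talagrand's
majorizing measure theorem}, arXiv:2605.30321.

\end{thebibliography}

\end{document}
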